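\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{Hilbert's fourteenth problem in dimension nine over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\P{\mathbf{P}}
\def\F{\mathbf{F}}
\def\ord{\operatorname{ord}}
\def\qed{\ QED }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

The invariant polynomials on a representation of a linear algebraic group
need not form a finitely generated algebra. This negative answer to Hilbert's
fourteenth problem is due to Nagata, whose group was the product
$(G_a)^{13}$ of thirteen additive groups, acting on $A^{32}$
\cite{NagataICM}. Mukai brought this down to $(G_a)^3$ acting on $A^{18}$
\cite{Mukai}. Both constructions need sufficiently general coefficients.
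Totaro removed that requirement: he found counterexamples over every field,
finite fields included, for $(G_a)^3$ on $A^{18}$, for $(G_a)^4$ on $A^{16}$,
and for $(G_a)^6$ on $A^{18}$ \cite[Theorem 0.1]{Totaro}.

Much smaller examples are known in characteristic zero. Freudenburg found one
of dimension 11 \cite{Freudenburg}, and Tevelev has recently found one of
dimension 7, for the group $(G_a)^2$ \cite{Tevelev}. Totaro asked whether
finite fields admit examples as small as Freudenburg's
\cite[section 1]{Totaro}. To my knowledge, 16 has remained the smallest
published dimension in positive characteristic. We answer Totaro's question
by cutting the dimension of his representation of $(G_a)^3$ in half.

\begin{theorem}
\label{main}
Let $k$ be a field.

(1) The group $(G_a)^3$ has a linear representation on $A^9$, defined over
the prime field of $k$, with infinitely generated ring of invariants.

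(2) If $k$ has characteristic different from 2 and is not algebraic over
a finite field, then $(G_a)^3$ has a linear representation on $A^7$ over $k$
with infinitely generated ring of invariants.
\end{theorem}

The representations are written out in Corollaries \ref{nine} and
\ref{seven}. The dimensions are new in positive characteristic. In
characteristic zero, part (2) only matches Tevelev's dimension. No
counterexample has dimension less than 6 (Lemma \ref{five}), so (2) is within
one of the best possible dimension, and (1) is within three. We do not
determine the exact minimum.

The geometry behind (1) is as follows. Blow up $\P^1\times \P^1$ repeatedly
at one smooth point of a cuspidal anticanonical curve, following the curve,
an even number of times. The N\'eron--Severi space of the resulting surface
contains a plane orthogonal to the canonical class whose two isotropic lines
are irrational. That irrationality rules out finite generation, unless
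certain $(-2)$-curves are present. Over a finite field we cannot remove those
curves by choosing general parameters. But they can be excluded by arranging
for Frobenius to interchange the two rulings. The representation stays small
because an action of $G_a$ in characteristic $p$ may involve $p$th powers
of the parameter. This lets a long chain of blow-ups be encoded by a fixed
number of variables.

\section{Related examples}

The small examples in characteristic zero do not automatically survive
reduction modulo $p$. For instance, the analogs in positive characteristic of
the nonlinear $G_a$-actions of Roberts, Freudenburg and Daigle--Freudenburg
all have finitely generated invariants \cite{DM}. Tevelev's proof adapts
Mumford's ruled surface and rests on a stable parabolic bundle with infinite
unitary monodromy.

Several ideas below are borrowed. Interpreting a ring of invariants as a
total coordinate ring is the method of Nagata and Mukai, and Tevelev applies
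it to weighted blow-ups. Turning a nonlinear action into a linear one by
adding variables and enlarging the group is the method of A'Campo-Neuen
\cite{ACampo} and Freudenburg. Totaro already used configurations whose
members are permuted by the Galois group. The analysis of negative curves by
restriction to an anticanonical curve is classical (see \cite{Harbourne}).
The two irrational rays in section \ref{cusp} occur in Dionne and Roth's study
of $\P^1\times\P^1$ blown up at an even number of general points \cite{DR}.
Section \ref{conic} is a variant of Zariski's example of a nef and big
divisor which is not semi-ample \cite{Zariski}.

\section{Valuations along a curve}

Taking invariants commutes with extension of the base field, and finite
generation can be tested after such an extension. So we assume in all proofs
that $k$ is algebraically closed.

Let $C=\{\Phi=0\}$ be a curve in the affine plane which passes through the
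origin and is smooth there. Choose $U$ so that $(U,\Phi)$ are local
coordinates at the origin, and let $\tau$ be a positive integer. For a nonzero
polynomial $f$, let $\nu(f)$ be the order of $f$ as a power series in $U$ and
$\Phi$, where $U$ has weight 1 and $\Phi$ has weight $\tau$. We call $\nu$ the
{\it valuation of depth $\tau$ along $C$}.

Blow up the origin, and then, $\tau-1$ more times, blow up the point where the
proper transform of $C$ meets the latest exceptional curve. The last
exceptional curve is given by $U=0$ in the coordinates $(U,\Phi/U^{\tau})$, so
$\nu$ is the order of vanishing along it. Write $E_l$ for the total transform
of the $l$th exceptional curve. Then $E_l^2=-1$, distinct $E_l$ are
orthogonal, and each $E_l$ contains the last curve $E_{\tau}$ with
multiplicity 1. Hence
$$\nu(f)=m_1+\cdots+m_{\tau},$$
where $m_l$ is the multiplicity of the proper transform of $\{f=0\}$ at the
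$l$th point blown up.

We will recognize this valuation inside a representation by the following
remark.

\begin{lemma}
\label{arc}
Let $K$ be an extension field of $k$. Substitute elements of $wK[[w]]$ for the
two coordinates on the plane, and suppose that
$$U=\alpha w+O(w^2),\qquad \Phi=\beta w^{\tau}+O(w^{\tau+1}),$$
with $\alpha,\beta\in K$ algebraically independent over $k$. Then every
nonzero polynomial $f$ becomes a power series of order exactly $\nu(f)$.
\end{lemma}

{\bf Proof. }The order is at least $\nu(f)$. The coefficient of $w^{\nu(f)}$
is the lowest-weight part of $f$ evaluated at $(\alpha,\beta)$, which is not
zero. \qed

\section{A cuspidal curve on $\P^1\times \P^1$, and representations of
$(G_a)^3$ on $A^9$}
\label{cusp}

This section proves Theorem \ref{main}(1) in positive characteristic.

\begin{corollary}
\label{nine}
Let $k$ be a field of characteristic $p>0$, and let $q=p^3$. Let $M$ be a
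$2\times 2$ matrix over $\F_p$ with nonzero trace whose characteristic
polynomial is irreducible over $\F_p$. Take coordinates $z,h,b,c,d$,
$x=(x_1,x_2)$, $y=(y_1,y_2)$ on $A^9$, viewing $x$ and $y$ as column vectors.
Let $(r,s,t)\in (G_a)^3$ fix $z$, $h$ and $x$, and act on the other
coordinates by
$$b\mapsto b+sz,\qquad c\mapsto c+2sb+s^2z+th,$$
and
\begin{align*}
d&\mapsto d+t^qz+r^qh, & y&\mapsto y+sMx+rx &&\text{if $p$ is odd,}\\
d&\mapsto d+r^qz+s^qh, & y&\mapsto y+rMx+tx &&\text{if $p=2$.}
\end{align*}
This representation has infinitely generated ring of invariants over $k$.
\end{corollary}

Such a matrix $M$ exists for every $p$. Of the $p^2-p$ elements of $\F_{p^2}$
outside $\F_p$, at most $p-1$ have trace zero, and we can take multiplication
by any of the others.

We deduce Corollary \ref{nine} from a statement about plane curves.

\begin{theorem}
\label{irrational}
Let $k$ have characteristic $p>0$, and let $\theta_1,\theta_2\in k$ be
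linearly independent over $\F_p$. Let $C\subset A^2$ be the curve parametrized
by
$$X_1=\theta_1u+u^2,\qquad X_2=\theta_2u+u^2.$$
Let $n\geq 5$ be prime to $p$, and let $\nu$ be the valuation of depth
$\tau=2n$ along $C$. Let
$T\subset k[x_1,x_2,w^{\pm 1},X_1,X_2]$ be the ring spanned by the elements
$$x_1^ix_2^jw^{-m}f(X_1,X_2)\quad\text{with}\quad
\deg_{X_1}f\leq i,\quad \deg_{X_2}f\leq j,\quad \nu(f)\geq m,$$
where $i,j\geq 0$ and $m\in \Z$. Then $T$ is not finitely generated over $k$.
\end{theorem}

Here $C$ is smooth, and in the definition of $\nu$ we can take
\begin{equation}
\label{coords}
U=\frac{X_1-X_2}{\theta_1-\theta_2},\qquad \Phi=X_1-\theta_1U-U^2.
\end{equation}

{\bf Proof. }The closure of $C$ in $\P^1\times \P^1$ is an irreducible curve
of bidegree $(2,2)$. Its only point outside $A^2$ is $(\infty,\infty)$. Let
$S$ be the surface obtained from $\P^1\times\P^1$ by the $\tau$ blow-ups along
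$C$. Write $H_1,H_2$ for the classes of the curves $X_1=\infty$ and
$X_2=\infty$, and put $E=E_1+\cdots+E_{\tau}$. The proper transform $D$ of the
closure of $C$ satisfies
$$D=2H_1+2H_2-E=-K_S,\qquad D^2=8-\tau<0.$$

The real N\'eron--Severi space of $S$ is an orthogonal direct sum
\begin{equation}
\label{split}
N^1(S)=P\oplus \R D\oplus
\Big\{\sum a_lE_l:\sum a_l=0\Big\},
\end{equation}
where $P$ is the plane of classes
$$L(i,j)=iH_1+jH_2-\frac{i+j}{n}E,\qquad i,j\in \R.$$
We have
$$L(i,j)^2=-\frac{2}{n}Q(i,j),\qquad Q(i,j)=(i+j)^2-nij.$$
The discriminant $(n-2)^2-4$ of $Q$ is positive and not a square, since
$n\geq 5$. So $P$ has signature $(1,1)$, and both edges of the closed convex
cone
$$P^+=\{L(i,j):Q(i,j)\leq 0,\ i,j\geq 0\}$$
are irrational.

The main step is to show that {\it the orthogonal projection
$\overline{\Gamma}\in P$ of every irreducible curve $\Gamma$ on $S$ lies in
$P^+$}. The class $L(n,n)=2D+(n-4)(H_1+H_2)$ has degree zero on $D$ and is
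therefore nef. It lies in the interior of $P^+$, and
$\overline{\Gamma}\cdot L(n,n)=\Gamma\cdot L(n,n)\geq 0$. So it is enough to
prove that $\overline{\Gamma}{}^2\geq 0$. Since $D$ projects to zero, we can
assume that $\Gamma\neq D$.

Write $\Gamma=iH_1+jH_2-\sum m_lE_l$ and $m=\sum m_l$. Let
$a\in\{0,\ldots,\tau-1\}$ be the residue of $m$ modulo $\tau$. By
(\ref{split}),
\begin{equation}
\label{square}
\overline{\Gamma}{}^2=\Gamma^2+\frac{(\Gamma\cdot D)^2}{\tau-8}
+\sum_{l}\Big(m_l-\frac{m}{\tau}\Big)^2
\geq \Gamma^2+\frac{(\Gamma\cdot D)^2}{\tau-8}+\frac{a(\tau-a)}{\tau}.
\end{equation}
The inequality holds because, for integers $m_l$ with given sum, the sum of
squares is least when they differ from each other by at most 1. We are done if
$\Gamma^2\geq 0$. Otherwise the adjunction formula
$\Gamma^2=2p_a(\Gamma)-2+\Gamma\cdot D$, together with $\Gamma\cdot D\geq 0$,
leaves two cases.

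In the first case, $\Gamma^2=-1$ and $\Gamma\cdot D=1$. Then $m=2(i+j)-1$ is
odd. As $\tau$ is even, $a$ is not zero, and (\ref{square}) gives
$$\overline{\Gamma}{}^2\geq -1+\frac{1}{\tau-8}+\frac{\tau-1}{\tau}>0.$$

In the second case, $\Gamma^2=-2$ and $\Gamma$ is disjoint from $D$. Then
$m=2(i+j)$ and $\overline{\Gamma}=L(i,j)$. Suppose that
$\overline{\Gamma}{}^2<0$. Write $a=2\rho$, so that $\rho$ is the residue of
$i+j$ modulo $n$. Inequality (\ref{square}) becomes
$$0<Q(i,j)\leq n-\rho(n-\rho).$$
If $\rho\neq 0$, the right side is at most 1. If $\rho=0$, then $n$ divides
$Q(i,j)$. So $Q(i,j)$ equals 1 or $n$, and in particular it is prime to $p$.

On the other hand, $(i,j)\neq (0,0)$, so $\Gamma$ is the proper transform of a
curve of bidegree $(i,j)$. That curve misses $(\infty,\infty)$, so it has an
equation $f(X_1,X_2)=0$ in which $X_1^iX_2^j$ has coefficient 1. Every other
monomial of $f$ restricts on $C$ to a polynomial in $u$ of degree at most
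$2(i+j)-2$. Thus
$$f(\theta_1u+u^2,\theta_2u+u^2)=u^{2(i+j)}+
(i\theta_1+j\theta_2)u^{2(i+j)-1}+\text{lower terms}.$$
Since $\Gamma$ is disjoint from $D$, the only root of this polynomial is
$u=0$. Hence $i\theta_1+j\theta_2=0$. By linear independence, $p$ divides $i$
and $j$, and therefore $p$ divides $Q(i,j)$. This contradiction completes the
main step.

The ring $T$ is graded by the triples $(i,j,m)\in \Z^3$. Let $\pi(i,j,m)\in P$
be the orthogonal projection of $iH_1+jH_2-(m/\tau)E$. This defines an
additive map $\pi$ taking values in the rational points of $P$. Let
$\Sigma\subset P$ be the convex cone generated by the images under $\pi$ of
the degrees of the nonzero homogeneous elements of $T$.

Up to a scalar, each such element is a product of copies of $x_1$, $x_2$, $w$,
and elements $x_1^ix_2^jw^{-\nu(f)}f$ with $f$ irreducible of bidegree
$(i,j)$. The degrees of these factors are sent by $\pi$ to the projections of
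$H_1$, $H_2$, $E_{\tau}$, and the proper transform of the closure of
$\{f=0\}$, respectively. By the main step, $\Sigma\subset P^+$.

Conversely, let $L=L(i,j)$ be a point of $P^+$ with $i$ and $j$ integers
divisible by $n$. Then $L$ is a divisor class with $K_S\cdot L=0$. We have
$H^2(S,L)=0$ by Serre duality, because $K_S-L$ has negative degree on the nef
class $H_1$. So Riemann--Roch gives $h^0(S,L)\geq 1+L^2/2>0$. A nonzero
section of $L$ is a polynomial $f$ of bidegree at most $(i,j)$ with
$\nu(f)\geq 2(i+j)$. Thus $L=\pi(i,j,2(i+j))$ belongs to $\Sigma$, and so
$\Sigma$ is dense in $P^+$.

If $T$ were finitely generated, then $\Sigma$ would be generated by finitely
many rational vectors. It would then be closed, hence equal to $P^+$. That is
impossible, since the edges of $P^+$ are irrational.
\qed (Theorem \ref{irrational})

\medskip
{\bf Proof of Corollary \ref{nine}. }The formulas define an action of
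$G=(G_a)^3$, because the $q$th power map is additive and $cz-b^2$ is sent to
$cz-b^2+thz$.

Let $\theta_1$ and $\theta_2=\theta_1^p$ be the eigenvalues of $M$. If
$\theta_2/\theta_1$ were in $\F_p$, applying Frobenius would show that it is
its own inverse. But $\theta_2\neq \theta_1$ by irreducibility, and
$\theta_2\neq -\theta_1$ since the trace is nonzero. So $\theta_1$ and
$\theta_2$ are linearly independent over $\F_p$. Over the algebraically closed
field $k$, the same change of basis in $x$ and in $y$ makes $M$ diagonal, with
entries $\theta_1,\theta_2$.

Suppose that $O(A^9)^G$ is finitely generated. Let $B=k[z,b,c,d,x,y]$ be the
coordinate ring of the $G$-stable hyperplane $h=1$. Every invariant on this
hyperplane extends to an invariant on $A^9$ by homogenizing, so $B^G$ is
finitely generated. Now adjoin $q$th roots $w$ and $e$ of $z$ and $d$, and
put
$$B'=k[w,b,c,e,x,y].$$
The action extends to $B'$, with $w$ fixed and
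$$e\mapsto e+tw+r\quad (p\text{ odd}),\qquad
e\mapsto e+rw+s\quad (p=2).$$
The ring $(B')^G$ lies between $B^G$ and $(B^G)^{1/q}$. The latter is a finite
$B^G$-module because $k$ is perfect, and so $(B')^G$ is finitely generated.

Put $\tau=q+1$ if $p$ is odd, and $\tau=q+2=10$ if $p=2$. In both cases
$\tau=2n$ with $n\geq 5$ prime to $p$. We will reach a contradiction by showing
that $(B')^G$ is the ring $T$ of Theorem \ref{irrational}.

In $B'[1/w]$, define
$$\hat{s}=\frac{b}{w^q},\qquad \hat{t}=c-\frac{b^2}{w^q},\qquad
\hat{r}=\begin{cases} e-w\hat{t} & (p\text{ odd}),\\
(e-\hat{s})/w & (p=2).\end{cases}$$
An element $(r,s,t)$ of $G$ translates $\hat{r},\hat{s},\hat{t}$ by $r,s,t$.
So the following functions are invariant, for $i=1,2$:
$$X_i=\begin{cases}
w^{\tau}(\theta_i\hat{s}+\hat{r}-y_i/x_i) & (p\text{ odd}),\\
w^{\tau}(\theta_i\hat{r}+\hat{t}-y_i/x_i) & (p=2).
\end{cases}$$
The ring $B'[1/(wx_1x_2)]$ is a polynomial ring in
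$X_1,X_2,\hat{r},\hat{s},\hat{t}$ over
$k[w^{\pm 1},x_1^{\pm 1},x_2^{\pm 1}]$. It follows that
\begin{equation}
\label{meet}
(B')^G=B'\cap k[w^{\pm 1},x_1^{\pm 1},x_2^{\pm 1},X_1,X_2].
\end{equation}
Substituting the definitions, we find in both cases that
\begin{equation}
\label{tube}
X_i=\theta_iu+u^2+w^{\tau}\Big(g-\frac{y_i}{x_i}\Big),
\end{equation}
where
\begin{align*}
u&=wb, & g&=e-wc &&\text{if $p$ is odd,}\\
u&=wb+w^{q+1}e, & g&=c+w^qe^2 &&\text{if $p=2$.}
\end{align*}

Grade $B'$ by $\Z^3$ as follows. The first two components are the degrees in
$(x_1,y_1)$ and in $(x_2,y_2)$. The third gives $w,b,e,c,x_i,y_i$ the weights
$-1,1,q+1,q+2,0,\tau$. Then $X_1$ and $X_2$ have degree zero. So (\ref{meet})
is spanned by those elements $x_1^ix_2^jw^{-m}f(X_1,X_2)$ which have no pole
along any of the three divisors $x_1=0$, $x_2=0$, $w=0$.

Along $x_1=0$, the function $X_1$ has a simple pole, while $X_2$ is regular
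and nonconstant. So $f(X_1,X_2)$ has a pole of order exactly $\deg_{X_1}f$
there. Likewise it has a pole of order $\deg_{X_2}f$ along $x_2=0$. Along
$w=0$, equations (\ref{coords}) and (\ref{tube}) give
$$U=bw+O(w^2),\qquad
\Phi=\bigg(g|_{w=0}+\frac{\theta_2\,y_1/x_1-\theta_1\,y_2/x_2}
{\theta_1-\theta_2}\bigg)w^{\tau}+O(w^{\tau+1}).$$
The two leading coefficients are algebraically independent. By Lemma
\ref{arc}, $f(X_1,X_2)$ vanishes to order exactly $\nu(f)$ along $w=0$. Thus
$(B')^G=T$, contradicting Theorem \ref{irrational}.
\qed (Corollary \ref{nine})

\section{An osculating conic, and representations of $(G_a)^3$ on $A^7$}
\label{conic}

When the base field is not algebraic over a finite field, we can use an element
of infinite order in the multiplicative group, and this saves two more
variables.

\begin{corollary}
\label{seven}
Either let $k$ have characteristic zero and put $\lambda=0$, or let $k$ have
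odd characteristic $p$ and let $\lambda\in k$ be transcendental over $\F_p$.
Take coordinates $x_0,\ldots,x_6$ on $A^7$. Let $(r,s,t)\in(G_a)^3$ fix $x_0$
and $x_1$, and act on the other coordinates by
\begin{align*}
x_2&\mapsto x_2+sx_0,\\
x_3&\mapsto x_3+sx_1+tx_0,\\
x_4&\mapsto x_4+6sx_2+tx_1+(r+3s^2)x_0,\\
x_5&\mapsto x_5+2\lambda sx_3+2\lambda tx_2+(r+\lambda s^2)x_1
+2\lambda stx_0,\\
x_6&\mapsto x_6+2sx_4+2tx_3+(2r+6s^2)x_2+2stx_1+(2rs+t^2+2s^3)x_0.
\end{align*}
This representation has infinitely generated ring of invariants over $k$.
\end{corollary}

Once again we start with a statement about plane curves. In this section,
$\deg f$ means the weighted degree of $f\in k[X,Y]$, with $\deg X=5$ and
$\deg Y=6$.

\begin{theorem}
\label{nontorsion}
Let $\theta_1,\theta_2\in k^*$, and suppose that $\theta_1/\theta_2$ is not a
root of unity. Let $C$ be the conic defined by
$\Phi=(X-\theta_1Y)(X-\theta_2Y)-Y$, and let $\nu$ be the valuation of depth 5
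along $C$. Let $T\subset k[x_0^{\pm 1},x_1,X,Y]$ be the ring spanned by the
elements
$$x_0^{-m}x_1^d f(X,Y)\quad\text{with}\quad \deg f\leq d,\quad \nu(f)\geq m.$$
Then $T$ is not finitely generated over $k$.
\end{theorem}

{\bf Proof. }We show that, among nonconstant polynomials $f$ not divisible by
$\Phi$, the ratio $\nu(f)/\deg f$ has supremum $2/5$, and that this supremum is
not attained.

The closure of $C$ in $\P^2$ is a smooth conic through the origin $O$, with two
points $P_i=[\theta_i,1,0]$ at infinity. Let $f$ be as above, and let $e$ be
its ordinary degree. By B\'ezout's theorem,
$$\nu(f)\leq \ord_O(f|_C)\leq 2e\leq \frac{2}{5}\deg f.$$
Suppose that equality holds throughout. Since $\deg f=5e$, the part of $f$ of
ordinary degree $e$ is $cX^e$ with $c\neq 0$. The divisor of $f$ on the
projective conic is $2eO-eP_1-eP_2$, which is also the divisor of $Y^e$. So
$f/Y^e$ is constant on the conic. Its values at $P_1$ and $P_2$ are
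$c\theta_1^e$ and $c\theta_2^e$, which are different. This contradiction shows
that $\nu(f)/\deg f<2/5$.

Next, compactify $A^2$ to the weighted projective plane $\P(1,5,6)$. Let $S$
be its weighted blow-up at $O$, with weights $(1,5)$ in the coordinates
$(X,\Phi)$. This is a $\Q$-factorial projective surface of Picard number 2.
The pullback $H$ of $O(1)$ and the exceptional curve $E$ satisfy
$$H^2=1/30,\qquad H\cdot E=0,\qquad E^2=-1/5,$$
and $\nu$ is the order of vanishing along $E$. The proper transform $D$ of the
closure of $C$ has class $12H-5E$, so $D^2=-1/5$. The two negative curves $D$
and $E$ span the cone of curves of $S$. By Kleiman's criterion, $dH-mE$ is
ample whenever $0<m<2d/5$. Some multiple of it then has a section which does
not vanish identically on $D$. This gives a polynomial $f$ not divisible by
$\Phi$ with $\nu(f)/\deg f\geq m/d$. So the supremum is $2/5$.

Suppose that $T$ is finitely generated. By factoring homogeneous generators, we
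can take the generators to be $x_0$, $x_1$, $x_0^{-5}x_1^{12}\Phi$, and
finitely many elements $x_0^{-\nu(f_l)}x_1^{\deg f_l}f_l$ with $f_l$
irreducible and not divisible by $\Phi$. Choose $\mu$ with $0\leq \mu<2/5$ and
$\nu(f_l)\leq \mu\deg f_l$ for all $l$. Given $f$ not divisible by $\Phi$,
write $x_0^{-\nu(f)}x_1^{\deg f}f$ as a linear combination of monomials in the
generators, all with the same exponents of $x_0$ and $x_1$. At least one of
these monomials does not involve $\Phi$. Hence $\nu(f)\leq \mu \deg f$, which
contradicts the value of the supremum. \qed (Theorem \ref{nontorsion})

\medskip
{\bf Proof of Corollary \ref{seven}. }On the open set $x_0x_1\neq 0$, put
$\xi=x_1/x_0$, and define functions $\hat{s},\hat{t},\hat{r},X,Y$ successively
by
\begin{align*}
x_2/x_0&=\hat{s},\\
x_3/x_0&=\hat{t}+\xi\hat{s},\\
x_4/x_0&=\hat{r}+\xi\hat{t}+3\hat{s}^2,\\
x_5/x_0&=\xi\hat{r}+\lambda(2\hat{s}\hat{t}+\xi\hat{s}^2)-\xi^5X,\\
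x_6/x_0&=2\hat{r}\hat{s}+\hat{t}^2+2\xi\hat{s}\hat{t}+2\hat{s}^3-\xi^6Y.
\end{align*}
Expanding the right sides shows that translating $\hat{r},\hat{s},\hat{t}$ by
$r,s,t$, with $x_0,x_1,X,Y$ fixed, gives the formulas of the corollary. So
those formulas define an action of $G=(G_a)^3$, and
$$O(A^7)^G=O(A^7)\cap k[x_0^{\pm 1},x_1^{\pm 1},X,Y].$$
If we give $x_i$ the degree $(1,i)\in \Z^2$, then $X$ and $Y$ have degree zero.
The ring of invariants is therefore spanned by the elements
$x_0^{-m}x_1^df(X,Y)$ with no pole along $x_0=0$ or $x_1=0$.

The functions $\xi^5X$ and $\xi^6Y$ are regular at the generic point of the
divisor $x_1=0$, and their restrictions to it are algebraically independent. So
$f(X,Y)$ has a pole of order exactly $\deg f$ there.

To find the order along $x_0=0$, let $W$ be the subspace $x_3=x_4=x_5=0$. At a
point of $W$ with $x_0=0$, the Jacobian matrix of $(x_3,x_4,x_5)$ with respect
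to $(s,t,r)$ is triangular, with diagonal entries $x_1$. So the action map
$G\times W\to A^7$ is \'etale at the generic point of the divisor $x_0=0$. We
can therefore compute the order of an invariant rational function along that
divisor after restricting it to $W$. Put
$$u=\frac{x_0x_2}{x_1^2},\qquad v=\frac{x_0^5x_6}{x_1^6}.$$
On $W$ we have $\hat{s}=\xi^2u$, $\hat{t}=-\xi^3u$ and
$\hat{r}=\xi^4(u-3u^2)$, and hence
$$X=u-(\lambda+3)u^2,\qquad Y=u^2-4u^3-v.$$
Let
$$\Phi=X^2+2(\lambda+1)XY+(\lambda^2+10\lambda+5)Y^2-Y.$$
When we substitute for $X$ and $Y$, the terms in $u^2$, $u^3$ and $u^4$ cancel.
So $\Phi=v+\gamma u^5+O(x_0^6)$ for a constant $\gamma$, while
$X=u+O(x_0^2)$. Lemma \ref{arc} applies with $U=X$ and $w=x_0$. It shows that
the order along $x_0=0$ is the valuation of depth 5 along the conic $\Phi=0$.
Thus $O(A^7)^G$ is a ring $T$ of the form considered in Theorem
\ref{nontorsion}.

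It remains to check the hypothesis on $\theta_1/\theta_2$. The quadratic part
of $\Phi$ gives $\theta_1\theta_2=\lambda^2+10\lambda+5\neq 0$ and
$$\frac{\theta_1}{\theta_2}+\frac{\theta_2}{\theta_1}+2
=\frac{4(\lambda+1)^2}{\lambda^2+10\lambda+5}.$$
In characteristic zero this equals $4/5$, which is not an algebraic integer. In
odd characteristic it is a nonconstant rational function of $\lambda$, and so
it is transcendental over $\F_p$. In neither case is $\theta_1/\theta_2$ a root
of unity. \qed (Corollary \ref{seven})

\medskip
Corollary \ref{seven} proves Theorem \ref{main}(2). In characteristic zero the
representation is defined over $\Q$, and adding a trivial 2-dimensional summand
gives (1). In positive characteristic, (1) is Corollary \ref{nine}.
\qed (Theorem \ref{main})

\section{The smallest dimension of a counterexample}

Tevelev proved that complex representations of $(G_a)^2$ of dimension at most 5
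have finitely generated invariants \cite[Theorem 6.1]{Tevelev}. To measure how
far Theorem \ref{main} could be improved, we check that the same bound holds
for all groups and all fields.

We use two known results. A reductive group acting on a finitely generated
algebra has finitely generated invariants, by Nagata and Haboush
\cite{NagataInv, Haboush}. Also, every finite-dimensional representation of
$G_a$ over a field has finitely generated invariants. The latter is due to
Weitzenb\"ock in characteristic zero, and to Bunnett in general
\cite[Theorem 1.1]{Bunnett}. Neither result was needed for Theorem \ref{main}.

\begin{lemma}
\label{five}
Over any field, a representation $V$ of a linear algebraic group $G$ with
$\dim V\leq 5$ has finitely generated ring of invariants.
\end{lemma}

{\bf Proof. }Replace $G$ by its image in $GL(V)$. By the theorem of Nagata and
Haboush, we can then replace $G$ by its unipotent radical, and we can assume
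that this is not trivial. If the general orbit has dimension 1, then any
subgroup $G_a\subset G$ has the same invariants as $G$, and the theorem of
Weitzenb\"ock and Bunnett applies. So assume that the general orbit has
dimension at least 2, hence codimension at most 3.

Let $R=O(V)^G$, and let $z$ be a nonzero invariant linear form. Unless
$R=k[z]$, there is a nonconstant homogeneous invariant $f$ not divisible by
$z$. Choose a general point $v\in V$. Its orbit lies in the hyperplane
$z=z(v)$, and is not dense there, because $f$ is not constant on that
hyperplane. A general 2-dimensional linear subspace $\Lambda$ containing $v$
therefore meets the orbit in a finite set. Also, $\Lambda$ meets the
codimension-2 cone $\{z=f=0\}$ only at the origin.

The first property of $\Lambda$ shows that $G\Lambda$ has dimension at least
$\dim Gv+2$. So its closure is either $V$ or a hypersurface. In the second case
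its equation is homogeneous and invariant, since $G$ has no nontrivial
characters. Thus the kernel of $R\to O(\Lambda)$ is either zero or generated by
one homogeneous element of positive degree. The second property shows that
$O(\Lambda)$ is a finite module over $k[z,f]$, and so the image of $R$ is
finitely generated. By induction on the degree, $R$ is generated by lifts of
homogeneous generators of the image together with the generator of the kernel.
\qed

\medskip
Let $N(k)$ be the least dimension of a representation over $k$ with infinitely
generated ring of invariants. We have shown that
$$6\leq N(k)\leq 9$$
for every field $k$, and that $N(k)$ is 6 or 7 under the hypothesis of Theorem
\ref{main}(2). The strongest possible statement would be that $N(k)=6$ for all
$k$, and I have been unable to prove or disprove it. In characteristic zero it
would follow from Tevelev's conjecture on a weighted blow-up of $\P(3,4,5)$
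\cite[Conjecture 1.5]{Tevelev}. Over finite fields, the dimensions left
undecided here are 6, 7 and 8.

\end{document}
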